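\documentclass[oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,amssymb,amsmath,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\sA}{\mathsf A}
\newcommand{\sP}{\mathsf P}
\newcommand{\sT}{\mathsf T}
\newcommand{\sV}{\mathsf V}
\newcommand{\sW}{\mathsf W}

\title{The Possible Dimensions of Curved Kakeya Sets in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A recent example \cite{Du} shows that a H\"ormander phase in $\R^3$ can have a Kakeya set of dimension $5/2$ although it admits no compression into a surface. We compute the least Hausdorff dimension of a Kakeya set for every real analytic H\"ormander phase in $\R^3$. It is given by an explicit local invariant, and it always belongs to $\{2,\frac{13}6,\frac{11}5,\frac94,\frac73,\frac52,3\}$. We realize five of these values by explicit phases and leave open whether $\frac{13}6$ and $\frac{11}5$ occur. The main step extends the volume estimate of Wang and Zahl from lines to the solutions of an arbitrary smooth system $x''=f(t,x,x')$.
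\end{abstract}

\maketitle

\section{Introduction}

Let $\phi(x,t;\xi)$ be real analytic near a point of $\R^2\times\R\times\R^2$. For $\ell=(w,\xi)$ define a curve $x(t)$ and a symmetric matrix $M(t)$ by
\[
\nabla_\xi\phi(x(t),t;\xi)=w,\qquad M(t)=\nabla_\xi^2\phi(x(t),t;\xi).
\]
We assume H\"ormander's conditions, which read
\[
\det\nabla_x\nabla_\xi\phi\ne0,\qquad \det M'(t)\neq0 .
\]
Fix a small closed disc $B$ of directions $\xi$, a small closed disc $B'$ of positions $w$, and a short interval $I$.

\begin{definition}
A compact set $K\subset\R^3$ is a $\phi$-Kakeya set if for every $\xi\in B$ there is $w\in B'$ such that $K$ contains the curve $\{(x(t),t):t\in I\}$. We write $d(\phi)$ for the infimum of $\dim_HK$ over these sets.
\end{definition}

Bourgain \cite{Bou} found a phase with a Kakeya set inside a surface, and Wang and Zahl \cite{WZ} proved that $d(\phi)=3$ for straight lines. Guo, Guth, Nadjimzadah, Shen and Zhang \cite{GGNSZ} showed that, for semialgebraic families, dimension $2$ occurs only if some Kakeya set lies in a surface. Du \cite{Du} gave a phase with no such compression and with a Kakeya set of dimension $5/2$; he also reports related work of Chen and Guo, which we have not seen. Nadjimzadah proved $d(\phi)\ge2.348$ for an open class of translation invariant phases \cite{N1}, settled the sticky case under Bourgain's condition \cite{N2}, and reduced many phases to the Kakeya conjecture for lines in higher dimensions \cite{N3}. None of these papers determines $d(\phi)$ when it lies strictly between $2$ and $3$.

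Theorem \ref{main} below determines $d(\phi)$ for every $\phi$. It shows that
\begin{equation}\label{list}
d(\phi)\in\Big\{2,\ \frac{13}6,\ \frac{11}5,\ \frac94,\ \frac73,\ \frac52,\ 3\Big\}.
\end{equation}
In particular, a phase with one Kakeya set of dimension less than $3$ has one of dimension at most $5/2$. Thus Du's example is the mildest compression there is. The lower bounds come from a structure theorem for unions of curved tubes, Theorem \ref{structure}. It also yields the Kakeya volume estimate under the polynomial Wolff axioms for all smooth families in $\R^3$, Corollary \ref{pwa}.

The theorem of Wang and Zahl is the only deep input. The use of grains goes back to \cite{KLT,Guth}, and the hairbrush to \cite{Wolff}. Our bookkeeping is a probabilistic form of the coarse dimension of \cite{Hru}. The upper bounds develop the mechanism of \cite{Du}. The conic case of Section \ref{planes} is the torsion-free path geometry of \cite{Gro,CDT}, and $\Psi$ is its curvature; we prove the facts that we need about it.

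\section{Compressing Planes}\label{planes}

Differentiating the equation of the curves gives $(\nabla_x\nabla_\xi\phi)\,dx(t)=dw-M(t)\,d\xi$. Since $I$ is short, the planes $\ker dx(t)$ are pairwise transversal. Moreover $(x(t),x'(t))$ are coordinates on the space of curves, so the curves solve an analytic system $x''=f(t,x,x')$. Put
\[
\omega_t=dx_1(t)\wedge dx_2(t),\qquad \omega_\infty=d\xi_1\wedge d\xi_2 .
\]
Let $S$ be an analytic submanifold of the space of curves on which $\xi$ is a submersion. At a point $\ell\in S$, let $U$ be the span of the restrictions of the forms $\omega_t$ to $T_\ell S$. A plane $V\subset T_\ell S$ is \emph{compressing} if $U$ vanishes on it, and \emph{transversal} if $\omega_\infty(V)\ne0$. Its \emph{defect} is the norm of the restriction of $U$ to $V$. Let $J_0$ be the rotation by a right angle.

\begin{lemma}\label{tri}
Suppose that $\omega_\infty|_{T_\ell S}\notin U$. Then one of the following holds.
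\begin{enumerate}
\item $\dim S\le3$. There is exactly one compressing plane, and it is transversal.
\item (Spherical case.) $\dim S=4$ and $\dim U=4$. There are a symmetric matrix $M_0$ and $e\in\R$ such that the compressing planes are the planes $V(\lambda)=\{dw=(M_0+\lambda J_0)d\xi\}$ with $\lambda^2=e$.
\item (Conic case.) $\dim S=4$ and $\dim U=3$. The compressing planes form a smooth conic $V(\lambda)$, where $\lambda\in\R P^1$ is the slope of the line $dx(t_0)V$ for any fixed $t_0$. On it $\omega_\infty$ is a nonzero quadratic form in $\lambda$.
\end{enumerate}
In (1) and (3) the defect is comparable to the distance to the set of compressing planes. In (2) a plane of small defect $\kappa$ is within $O(\kappa)$ of some $V(\lambda)$ with $\lambda^2-e=O(\kappa)$.
\end{lemma}

\begin{proof}
If $\dim S=2$, then $U=0$. If $\dim S=3$, the kernels of the forms $\omega_t$ are distinct lines, apart from at most one $t$. Hence $\dim U=2$, and $U$ annihilates exactly one bivector up to scale. This bivector is decomposable.

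Let $\dim S=4$. On the plane $dw=A\,d\xi$ the form $\omega_t$ is proportional to $\det(A-M(t))$. So $U$ is identified with the span of the vectors $(1,M(t),\det M(t))$, and $\omega_\infty$ with $(0,0,1)$. The hypothesis says that $\det M(t)$ is an affine function of $M(t)$. Equivalently, $\det(M(t)-M_0)$ equals a constant $-e$ for some symmetric $M_0$. For symmetric $A_0$,
\[
\det(M_0+A_0+\lambda J_0-M(t))=\lambda^2-e+\det A_0+\operatorname{tr}\big(A_0\operatorname{adj}(M_0-M(t))\big).
\]
If the curve $M(t)$ lies in no affine plane, this gives (2); in Pl\"ucker coordinates the same identity shows that no plane with $\omega_\infty=0$ is compressing. Otherwise $U$ is spanned by three of the forms $\omega_t$. The compressing planes are then those which meet three pairwise transversal planes. They form a regulus, which is a transverse linear section of the Grassmannian and spans the annihilator of $U$. This gives (3).
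\end{proof}

In cases (2) and (3) we shall see that $\partial_\lambda V$ is an isomorphism from $V$ to $T_\ell S/V$. Hence, on the space of pairs $(\ell,\lambda)$, the planes $V(\lambda)$ have a unique lift $\cD$ with $[\cD,\cD]\subset\cD+\R\partial_\lambda$. Indeed, adding $a_1\partial_\lambda,a_2\partial_\lambda$ to a frame $X_1,X_2$ changes its bracket by $a_1\partial_\lambda X_2-a_2\partial_\lambda X_1$ modulo $V+\R\partial_\lambda$. A plane field $V(\lambda_0(\ell))$ is therefore integrable exactly when $\cD$ is tangent to the graph of $\lambda_0$. Let $\Psi$ be the $\partial_\lambda$ component of the bracket of $\cD$; it is defined up to a nonvanishing factor. We can choose a coframe $\eta^0,\eta^1,\eta^2,\varpi^1,\varpi^2$ such that $\eta^1,\eta^2$ define $V(\lambda)$, the three forms $\eta^i$ define $\cD$, and
\begin{equation}\label{streq}
d\eta^i\equiv\eta^0\wedge\varpi^i \bmod(\eta^1,\eta^2)\quad(i=1,2),\qquad
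d\eta^0\equiv\Psi\,\varpi^1\wedge\varpi^2\bmod(\eta^0,\eta^1,\eta^2).
\end{equation}
In case (2) the isomorphism is $J_0$. In case (3) it is visible from the next lemma. Write $x=(y,z)$, and use the coordinates $(y,z,b,a)=(x(t_0),x'(t_0))$.

\begin{lemma}\label{quartic}
In the conic case put $q=f^z-\lambda f^y$. Then $\cD$ is spanned by
\[
Z=\partial_b+\lambda\partial_a,\qquad Y=\partial_y+\lambda\partial_z+\tfrac12(Zq)\partial_a+\tfrac12(Z^2q)\partial_\lambda,
\]
and $\Psi=\frac12Z^3q$ has degree at most $4$ in $\lambda$. If $\Psi\not\equiv0$ has a quadruple root $\lambda_0$ on an open set, then $V(\lambda_0)$ is integrable.
\end{lemma}

\begin{proof}
The plane $V$ consists of Jacobi fields with $\dot z=\lambda(t)\dot y$ for all $t$, where dots denote variations. The Jacobi equation gives $\lambda''\dot y+2\lambda'\dot y'=\dot f^z-\lambda\dot f^y$. The field with $\dot y(t_0)=0$ gives $2\lambda'=Zq$. So $Z$ and $Y$ project to a basis of $V$, and $[Z,Y]=\frac12(Z^3q)\partial_\lambda$.

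For every $f$ one has
\[
Z^2\Psi_{\lambda\lambda}-6Z\partial_a\Psi_\lambda+12\,\partial_a^2\Psi=0 .
\]
It suffices to check this when $f$ is an exponential in $(b,a)$. Then $\Psi$ is the cube of the symbol of $Z$ times a linear function of $\lambda$, and the identity is immediate. Inserting $\Psi=F(\lambda-\lambda_0)^4$ and setting $\lambda=\lambda_0$ gives $24F(Z\lambda_0)^2=0$. Thus the lift of the line $V\cap\ker dx(t_0)$ is tangent to the graph of $\lambda_0$. As $t_0$ varies these lines span $V$.
\end{proof}

We call the plane in case (1) a \emph{root of order} $2$. In the spherical case, a real zero of $\lambda^2-e$ of multiplicity $m$ is a root of order $m+1$. In the conic case, a zero of $\Psi$ in $\R P^1$ of multiplicity $m$ is a root of order $m+3$.

All these conditions are subanalytic \cite{BM}. By descending induction on the dimension, we partition $B'\times B$ into finitely many connected subanalytic analytic submanifolds, called \emph{pieces}, on each of which $\xi$ has constant rank. On the pieces of rank $2$ we arrange that the following are constant: $\dim U$, the case, the multiplicities of the roots, the order of vanishing of $\omega_\infty$ at each root, and the vanishing or not of the integrability obstruction of each root.

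\begin{definition}\label{cdef}
Let $S$ be a piece of rank $2$. If $\omega_\infty|_S\in U$, put $c(S)=0$. Otherwise let $c(S)$ be the largest of the following numbers that applies, and $0$ if none does:
\begin{itemize}
\item $1$, if there is an integrable transversal root, or if $S$ is conic and $\Psi\equiv0$;
\item $1-1/k$, if there is a non-integrable transversal root of order $k$;
\item $2/3$, if $S$ is conic;
\item $3/4$, if $S$ is conic and $\omega_\infty$ has a simple zero at a quadruple root.
\end{itemize}
Put $c(\xi)=\max\{c(S):\xi\in\xi(S)\}$. This function is defined and locally constant off a closed subanalytic set $B_0\subset B$ of dimension at most $1$. Let $c(\phi)$ be its minimum on $B\setminus B_0$.
\end{definition}

We enlarge $B_0$ so that it contains $\partial B$ and the images of the pieces of rank less than $2$.

\begin{theorem}\label{main}
Let $\phi$ be a real analytic H\"ormander phase in $\R^3$.
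\begin{enumerate}
\item $d(\phi)=3-c(\phi)$, and some $\phi$-Kakeya set has exactly this dimension.
\item $d(\phi)$ is one of the seven numbers in \eqref{list}.
\item Each of $2$, $9/4$, $7/3$, $5/2$ and $3$ occurs.
\end{enumerate}
\end{theorem}

The values $11/5$ and $13/6$ require a non-integrable double or triple root of $\Psi$. We have not decided whether they occur.

\begin{proof}[Proof of (2) and (3), assuming (1)]
By Lemma \ref{quartic}, a non-integrable root has order $2\le k\le6$. This gives (2).

Bourgain's phase has $d=2$. If $M(t)$ moves along a line, which is Bourgain's condition, then $\det M(t)$ is not affine in $M(t)$. So $\omega_\infty\in U$ on every piece, and $d=3$.

For the other values, note that a piece of dimension at most $3$ has $c\le1/2$ unless it contains a surface whose tangent planes are transversal and compressing. In the conic case, \eqref{streq} shows that such a surface lifts to an integral surface of $\cD$ on which $\Psi=0$.

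The phase of \cite{Du} has
\[
M(t)=\begin{bmatrix}t+\xi_1t^2+t^3&t^2\\t^2&t\end{bmatrix}.
\]
It is spherical, with $e=(1+\xi_1^2)^2/4>0$, and by \cite[Lemma 2.1]{Du} it has no such surface. Hence $d=5/2$.

Let $\phi=x\cdot\xi+t\xi_1\xi_2+t^2\xi_1^4$. With $(y,z)=(x_2,x_1)$ the curves solve $y''=0$, $z''=8y'^3$. For $\xi_1\ne0$ we are in the conic case, with $\Psi=24$ and $\omega_\infty(Z,Y)=\pm12b^2$ at $t_0=0$. The only root is $\lambda=\infty$, where $\omega_\infty$ has a double zero. Hence $d=7/3$.

Let $\phi=x\cdot\xi+t\xi_2/\xi_1+t^2\xi_1e^{\xi_2/\xi_1}$ near $\xi=(1,0)$. Put $u=\xi_2/\xi_1$, $\varrho=1/\xi_1$ and $\vartheta=e^{-u}(d\varrho+\lambda\varrho\,du)$. On the plane
\[
dw_1+u\,dw_2=\varrho\vartheta,\qquad dw_2=\lambda\varrho\vartheta
\]
we have $dx_1+u\,dx_2=\varrho(\vartheta+t\,du)$ and $dx_2=(\lambda\varrho-te^u)(\vartheta+t\,du)$. So these planes are compressing, and the one remaining plane of the conic is not transversal. Differentiating their equations shows that $\cD$ is given by
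\[
d\lambda=-\lambda^2du-\varrho^{-1}e^u(1+3\lambda)\vartheta ,
\]
and that $d\vartheta=2\lambda\,du\wedge\vartheta$ along $\cD$. Differentiating again gives $\Psi=(1+2\lambda)(1+6\lambda)$, up to a factor. Both roots are constant, whereas $d\lambda\neq0$ on $\cD$ there. They are therefore non-integrable of order $4$, and $d=9/4$.
\end{proof}

\section{Counting with Random Curves}\label{counting}

From now on $\delta$ runs through a sequence tending to $0$, and all objects may depend on $\delta$. A \emph{scale} is a power of $\delta$. An event is \emph{negligible} if its probability is at most $\delta^c$ for some $c>0$, and \emph{large} if its probability is $\delta^{o(1)}$. We write $A\lesssim A'$, or $A=O(A')$, if the event $|A|>\delta^{-\eps}A'$ is negligible for every $\eps>0$. We write $A\approx A'$ if $A\lesssim A'\lesssim A$, and $A\ll A'$ if $A\lesssim\delta^cA'$ for some $c>0$. The dyadic cube of side about $r$ containing $v$ is $[v]_r$.

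Let $\sA$ be a random variable with at most a power of $\delta^{-1}$ values. Let $N(\sA\mid\sV)$ be the reciprocal of the conditional probability, given $\sV$, of the value taken by $\sA$. One should think of it as the number of values of $\sA$. By Markov's inequality, $N(\sA\mid\sV)\lesssim n$ if $\sV$ leaves only $n$ possible values, and
\[
N(\sA,\sA'\mid\sV)=N(\sA\mid\sV)\,N(\sA'\mid\sA,\sV),\qquad N(\sA\mid\sV,\sV')\lesssim N(\sA\mid\sV).
\]

Conditioning on a large event $G$ preserves all relations $\lesssim$, including those involving $N$, because $\mathbb P(G\mid\sV)\gtrsim1$ on $G$. We condition on large events and pass to subsequences without comment. By pigeonholing and a diagonal argument, we may thus assume that each of countably many quantities is $\approx$ a nonrandom scale. In the same way, an estimate proved with a loss $\delta^{-\eps}$ for every $\eps>0$ holds with $\lesssim$.

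We say that $\sV$ \emph{determines} $\sA$ if $N(\sA\mid\sV)\approx1$. We may then assume that $\sA$ is a function of $\sV$, namely its most likely value. A \emph{copy over} $\sV$ is a conditionally independent copy given $\sV$. A real variable $v$ is \emph{spread} given $\sV$ if $N([v]_\theta\mid\sV)\gg1$ for every scale $\theta\ll1$.

Let all derivatives of $f$ be $\lesssim1$. A \emph{random curve} is a random solution $\ell$ of $x''=f(s,x,x')$ with $|x|+|x'|\lesssim1$, taking at most a power of $\delta^{-1}$ values, together with a random time $t$ whose conditional density given $\ell$ is $\lesssim1$. We put $p=(t,x(t))$. Note that $N([t]_r\mid\ell)\approx1/r$.

The first lemma is a form of C\'ordoba's argument \cite{Cor}.

\begin{lemma}\label{two}
If $\sA'$ is a copy of $\sA$ over $(\sP,\sV)$, then
\[
N(\sP\mid\sV)\gtrsim N(\sP\mid\sA,\sV)^2/N(\sP\mid\sA,\sA',\sV).
\]
\end{lemma}

\begin{proof}
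Omitting $\sV$, we have $N(\sP,\sA)^2/N(\sP)\approx N(\sP,\sA,\sA')\lesssim N(\sA)^2N(\sP\mid\sA,\sA')$.
\end{proof}

\begin{lemma}\label{remez}
Let $v=(v_1,\dots,v_n)$ satisfy $|v|\lesssim1$, and let each $v_i$ be spread given $\sV$ and $[v_1,\dots,v_{i-1}]_\rho$. Let $F$ be a function determined by $\sV$, all of whose derivatives are $\lesssim\kappa/\rho$. If $|F(v)|\lesssim\kappa$, then all derivatives of $F$ are $\lesssim\kappa$ on a fixed cube of side $\approx1$ around $v$.
\end{lemma}

\begin{proof}
Let $n=1$ and fix $\eta>0$. The exponent of $N([v]_{\delta^u}\mid\sV)$ is continuous and nondecreasing in $u$. It vanishes at $0$ and is positive at $\eta$. So for some $u\in(0,\eta)$ it is strictly larger at $u+\eta'$ than at $u$, for every $\eta'>0$. Take $k+1$ copies of $v$ over $(\sV,[v]_{\delta^u})$. They are $\delta^{u+\eta'}$-separated, and $|F|\lesssim\kappa$ at each of them. For $k$ large, $F$ is within $O(\kappa)$ of its Taylor polynomial of degree $k$ on $[v]_{\delta^u}$. Lagrange interpolation gives $|F^{(j)}(v)|\lesssim\kappa\delta^{-ju-k\eta'}$. Letting $\eta'\to0$ and then $\eta\to0$, we get $|F^{(j)}(v)|\lesssim\kappa$.

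For general $n$, apply this to $v_n,\dots,v_1$ in turn, freezing the earlier variables at the centre of their $\rho$-cube. Taylor's formula extends the bounds to distance $\delta^\eta$ from $v$ for every $\eta>0$, and hence to some distance $\approx1$. Finally pigeonhole the cube.
\end{proof}

\begin{theorem}[Corollary 1.10, \cite{WZ}]\label{WZ}
For every $\eps>0$ there is $K$ such that the following holds for small $\rho$. Let $\mathbb T$ be a set of essentially distinct $\rho$-tubes in the unit ball of $\R^3$, such that every convex set $W$ contains at most $m|W|/|T|$ of them. If $Y(T)\subset T$ and $|Y(T)|\ge\lambda|T|$, then $|\bigcup Y(T)|\ge\rho^\eps\lambda^Km^{-1}(\#\mathbb T)|T|$.
\end{theorem}

\begin{lemma}\label{convex}
Let $\rho\ll1$. Suppose that, given $\sV$, we have a random curve which is within $O(\rho)$ of a line segment of length $\approx1$. Then there is a convex set $\sW$ containing the $\rho$-neighbourhood of the segment, which is determined both by $(\sV,\ell)$ and by $(\sV,[p]_\rho)$, such that $N([p]_\rho\mid\sV,\sW)\approx|\sW|/\rho^3$.
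\end{lemma}

\begin{proof}
Fix a value of $\sV$. The typical values of $[p]_\rho$ form a set $E$ of volume $\lesssim\rho^3N([p]_\rho)$, which has density $\gtrsim1$ in the typical tubes. Round these tubes to essentially distinct ones. Choose a convex set maximizing the ratio $|T|\,\#\{T\subset W\}/|W|$, remove its tubes, and repeat. The tubes removed while the ratio lies in $[m,2m]$ satisfy the hypothesis of Theorem \ref{WZ} with $2m$. Hence the sets chosen in this range have total volume $\lesssim|E|$. There are only logarithmically many ranges. So the set $\sW$ assigned to $\ell$ satisfies
\[
N(\sW)|\sW|\lesssim\rho^3N([p]_\rho)\lesssim\rho^3N([p]_\rho,\sW)\lesssim N(\sW)|\sW| .
\]
All these quantities are comparable, which is the claim.
\end{proof}

\begin{lemma}\label{yomdin}
Let $F$ map a square of side $\approx R$ to $\R^2$, with $|\partial^\alpha F|\lesssim R^{1-|\alpha|}$ for $\alpha\ne0$ and with Jacobian $\lesssim J$. For a scale $H\le R$, its image is covered by $\lesssim R/H+JR^2/H^2$ discs of radius $H$.
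\end{lemma}

\begin{proof}
For polynomials of bounded degree this is the standard entropy bound for near-critical values \cite{YC}. In general, cut the square into squares of side $\delta^\eta R$, use Taylor polynomials, and let $\eta\to0$.
\end{proof}

\section{A Union of Plates}

Let $f$ be a fixed smooth function. Suppose that $\ell$ lies in a fixed compact subset of a submanifold $S$ of the space of solutions. Let $F=0$ be local equations of $S$; we allow $S$ to be open.

\begin{definition}
A patch of size $R$ and defect $\kappa$ is a map $\Sigma$, from a square of side $\approx R$ to the space of solutions, with $|\partial_1\Sigma\wedge\partial_2\Sigma|\gtrsim1$ and $|\partial^\alpha\Sigma|\lesssim R^{1-|\alpha|}$ for $\alpha\neq0$, such that
\[
|\partial^\alpha\partial_s^j\,\omega_s(\partial_1\Sigma,\partial_2\Sigma)|\lesssim\kappa R^{-|\alpha|},\qquad |\partial^\alpha F(\Sigma)|\lesssim\kappa R^{1-|\alpha|}
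\]
for all $\alpha,j$ and all $s$ in an interval of length $\approx1$.
\end{definition}

By Lemma \ref{yomdin}, the curves of a patch lie in a curved plate of width $R$ and thickness $\kappa R$. The next theorem says that every union of curved tubes consists of essentially disjoint plates of this kind.

\begin{theorem}\label{structure}
For every random curve and every scale $\rho\le1$ there are scales $\rho\le H\le R\le1$ and a random variable $\sW$ such that
\[
N(\sW)\,RH\lesssim\rho^3N([p]_\rho),
\]
and $\sW$ determines a patch of size $R$ and defect $H/R$ passing within $O(H)$ of $\ell$.
\end{theorem}

\begin{corollary}\label{pwa}
For every smooth $f$ and $\eps>0$ there are $\eta,D>0$ such that the following holds for small $\delta$. Let $\mathbb T$ be a $\delta$-separated subset of a fixed compact set of solutions on $I$. Suppose that every semialgebraic set $W$ of complexity at most $D$ contains the $\delta$-neighbourhood of an arc of length $\delta^\eps$ from at most $m\delta^{-2}|W|$ of them. If each of them spends time at least $\delta^\eta$ in a union $E$ of $\delta$-cubes, then $|E|\ge\delta^{2\eps}m^{-1}\delta^2\#\mathbb T$.
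\end{corollary}

\begin{proof}
Take counterexamples with $\eta\to0$ and $D\to\infty$. Choose $\ell$ uniformly, and $t$ uniformly among its times in $E$. Theorem \ref{structure} gives $N(\sW)RH\lesssim|E|$. Cut the square and the interval of each patch into parts of relative size $\delta^\eps$. Some part is within $O(H)$ of $\gtrsim\delta^{2\eps}\#\mathbb T/N(\sW)$ curves. By Taylor's formula and Lemma \ref{yomdin}, their arcs lie in a semialgebraic set of bounded complexity and volume $\lesssim\delta^\eps RH$. Hence $|E|\gtrsim\delta^\eps m^{-1}\delta^2\#\mathbb T$, a contradiction.
\end{proof}

Write $N([p]_{\delta^h})\approx\delta^{-\mathcal P(h)}$. The function $\mathcal P$ is nondecreasing and $3$-Lipschitz. Call a scale $H$ \emph{porous} if $N([p]_H\mid[p]_{H'})\ll(H'/H)^3$ whenever $H'\gg H$. The scale $\delta^h$ is porous if $\mathcal P'(h)<3$, or if $h$ is a density point of $\{\mathcal P'<3\}$.

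Fix $H$. A random variable is \emph{$r$-local} if it is determined both by $[p]_H$ and by $(\ell,[t]_r)$. Order the coordinates of $x$ as $(y,z)$. The \emph{$r$-square} is a square of side $\approx r$ around $(t,y(t))$. A \emph{grain of length $r$} is an $r$-local polynomial $g(s,y)$ of bounded degree, with $|\nabla g|\lesssim1$ on the $r$-square, such that for one of the two orderings
\[
\Delta(s):=z(s)-g(s,y(s))=O(H)\qquad\text{for }s\in[t]_r .
\]

\begin{proposition}\label{grow}
Let $H=\delta^h\ll1$ and $\eps,\sigma>0$. Suppose that
\begin{enumerate}
\item[(a)] $N([x'(t)]_\theta\mid[p]_H)\gtrsim\theta^{-\eps}$ for $H\le\theta\le1$;
\item[(b)] $h$ is a density point of $\{\mathcal P'<3-\sigma\}$.
\end{enumerate}
Then for every $u>0$ there is a grain of length at least $\delta^u$. The same holds if every $N$ is conditioned on a fixed function of $\ell$, on which $f$ may depend.
\end{proposition}

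\begin{proof}
The extra conditioning plays no role, and we omit it.

\smallskip\noindent\emph{Step 1: a first grain.}
In a cube of side $H^{1/2}$ the curves are straight up to $O(H)$. Apply Lemma \ref{convex} in the cube containing $p$. If the least width of the convex set were $H'\gg H$, we would have $N([p]_H\mid[p]_{H'})\gtrsim(H'/H)^3$. But $H$ is porous. So the set lies within $O(H)$ of a plane, which is a grain of length $H^{1/2}$.

Let $g$ be a grain of length $r\ge H^{1/2}$, and put $b=y'(t)$. Since $\Delta$ is small and smooth, interpolation gives $\Delta'=O(H/r)$ and $\Delta''=O(H/r^2)$. So $b$ and $[p]_H$ determine $z'(t)$ up to $O(H/r)$, and (a) holds for $b$ when $\theta\ge H/r$. In particular $b$ is spread given $[p]_H$. If $\sV$ is $r'$-local and determines $[t,y]_{r'}$, we deduce that
\begin{equation}\label{fill}
N([t,y]_H\mid\sV)\approx(r'/H)^2 .
\end{equation}
This is Lemma \ref{two} with $\sA=\ell$ and $\sP=[t,y]_H$. Indeed, $\ell$ leaves $\approx r'/H$ values of $\sP$, and $\ell$ and its copy cross at an angle $\approx1$.

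\smallskip\noindent\emph{Step 2: the equation of a grain.}
Write $D_b^2g=g_{ss}+2bg_{sy}+b^2g_{yy}$, and put
\[
Q_g(s,y,b)=f^z-g_yf^y-D_b^2g ,
\]
where $f$ is evaluated at $(s,y,g,b,g_s+bg_y)$. Then
\begin{equation}\label{Delta}
\Delta''=Q_g(s,y,y')+O(|\Delta|+|\Delta'|).
\end{equation}
So $Q_g=O(H/r^2)$ at the random point. By \eqref{fill} we may apply Lemma \ref{remez} on the $r$-square, with $\rho=H/r$. We get
\begin{equation}\label{Qg}
|\partial_{s,y}^\alpha\partial_b^kQ_g|\lesssim Hr^{-2-|\alpha|}
\end{equation}
on the $r$-square, for $b$ in a fixed interval $I_b$ of length $\approx1$. Fix $b\in I_b$ and take $k=0,1,2$. This expresses the Hessian of $g$ as a fixed smooth function of $(s,y,g,\nabla g)$, plus an error obeying \eqref{Qg}. By induction on $|\alpha|\ge1$,
\begin{equation}\label{gder}
|\partial^\alpha g|\lesssim1+Hr^{-|\alpha|}.
\end{equation}
We may therefore replace $g$ by its Taylor polynomial of degree $D$, where $r^{D/2}\le H$.

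Suppose that the proposition fails. Then $D$ can be taken bounded, so a diagonal argument gives a grain of the greatest possible length $r\ll1$. We shall derive a contradiction.

\smallskip\noindent\emph{Step 3: neighbouring grains agree.}
Let $L=\delta^{-\eta}$, with $\eta>0$ very small, and put $r_1=rL$. Constants $C$ do not depend on $\eta$. On the $r_1$-square we have
\begin{equation}\label{Qbig}
|\partial_{s,y}^\alpha\partial_b^kQ_g|\lesssim HL^Cr^{-2}r_1^{-|\alpha|}.
\end{equation}
For $|\alpha|>D$ this follows from \eqref{gder} and the chain rule, since $\deg g\le D$ and $r_1^D\le H$. For $|\alpha|\le D$ it then follows from \eqref{Qg} and Taylor's formula. By \eqref{Delta}, $|\Delta|+r|\Delta'|\lesssim HL^C$ on $[t]_{r_1}$.

Let $t^*$ be a copy of $t$ over $(\ell,[t]_{r_1})$, with point $p^*$ and grain $g^*$. Put $\sV=(g,[t,y]_r)$. Let $\vartheta\ge H/r_1$ be the least scale such that $(\sV,[p^*]_H)$ determines $[x'(t^*)]_\vartheta$. Then it also determines the tube
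\[
\sT=([x(t_0)]_{\vartheta r_1},[x'(t_0)]_\vartheta),
\]
where $t_0$ is the left endpoint of $[t]_{r_1}$. If $\vartheta\gg H/r_1$, a copy of $\ell$ over $(\sV,[p^*]_H)$ meets $\ell$ at an angle $\approx\vartheta$, so they share $\lesssim1/\vartheta$ cubes. Lemma \ref{two} gives $N([p^*]_H\mid\sV,\sT)\gtrsim\vartheta(r_1/H)^2$. This bound is trivial if $\vartheta\approx H/r_1$.

Since $p^*$ is within $HL^C$ of the graph of $g$, we have $N([p^*]_H\mid\sV)\lesssim L^C(r_1/H)^2$. Hence $N(\sT\mid\sV)\lesssim L^C/\vartheta$. By (a) and \eqref{fill},
\[
\vartheta^{-\eps}(r/H)^2\lesssim N([p]_H,[x'(t)]_\vartheta\mid\sV)\lesssim N(\sT\mid\sV)\,\frac rH\,\frac{\vartheta r_1}H\lesssim L^C(r/H)^2 .
\]
Thus $\vartheta\gtrsim L^{-C}$. The graphs of $g$ and $g^*$ are both nearly tangent at $p^*$ to $\ell$ and to its copy. It follows that $|g-g^*|+r|\nabla g-\nabla g^*|\lesssim HL^C$ there. By \eqref{Qbig}, $g$ and $g^*$ approximately solve the same equation for the Hessian. Gronwall's inequality along rays gives $|g-g^*|\lesssim HL^C$ on the $r_1$-square.

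Let $G$ be $g$ rounded to this accuracy. Since $g$ and $g^*$ are independent given $(\ell,[t]_{r_1})$, the variable $(G,[t,y]_{r_1})$ is $r_1$-local. We condition on it from now on.

\smallskip\noindent\emph{Step 4: the model.}
Replace $z$ by $z-G(s,y)$. Measure $s,y$ in units of $r$ and $z$ in units of $H$; the notation $[p]_H$ keeps its meaning. By \eqref{Delta} the curves solve
\[
y''=0,\qquad z''=Q(s,y,y'),\qquad Q=r^2H^{-1}Q_G,
\]
up to errors $O(rL^C)$. These are smaller than every power of $L$ used below, and we ignore them. We have $|\partial^\alpha_{s,y}\partial_b^kQ|\lesssim L^{C-|\alpha|}$. Let $\beta$ be the value of $\partial_y(g-G)$ at $p$, in the new units. It is determined by $[p]_H$. Two curves $\ell,\ell_1$ through $[p]_H$ satisfy
\begin{equation}\label{tangent}
z_1'-z'=\beta(b_1-b)+O(1).
\end{equation}

Put $\cK=Q_y-\frac12(\partial_s+b\partial_y)Q_b$. Both $Q_{bbb}$ and $\cK$ vanish when $Q$ has the form $D_b^2G_1$. Let $\mu$ and $\nu$ be the sizes of $|Q_{bbb}|+L^{-1}$ and $|\cK|+L^{-1}$ at the random point. Since $Q$ differs from $r^2H^{-1}Q_g$ by $D_b^2(g-G)$, \eqref{Qg} gives $\mu,\nu\lesssim1$. By \eqref{fill} and Lemma \ref{remez} on the $L$-square,
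\[
|\partial^\alpha_{s,y}\partial^k_bQ_{bbb}|\lesssim\mu L^{-|\alpha|},\qquad|\partial^\alpha_{s,y}\partial^k_b\cK|\lesssim\nu L^{-|\alpha|}.
\]

Let $A_0+2bA_1+b^2A_2$ be the quadratic Taylor polynomial of $Q$ at some $b_*\in I_b$. The linear Taylor polynomial of $\cK$ at $b_*$ is $(\partial_yA_0-\partial_sA_1)+b(\partial_yA_1-\partial_sA_2)$. Hence, for $1\le X\le L^{1/2}$, the Poincar\'e lemma and Taylor's formula give a polynomial $G_1$ of bounded degree on the $X$-square with
\begin{equation}\label{straight}
Q-D_b^2G_1=O(\mu|b-b_*|^3+\nu X),
\end{equation}
together with the corresponding bounds for derivatives.

We also need to express porosity in terms of $z$. Let $\sV$ be $\varphi$-local, and let $z^*$ be $z$ minus a function of $(s,y)$ which is determined by $\sV$ and has slope $\lesssim L^C$. Suppose that $\varphi\ge L^{-C}$, that $1\le\rho\le\rho'\le L^C$, and that $|(z^*)'|\lesssim\rho/\varphi$ along the curve. Then $(\sV,[t,y]_\varphi,[z^*]_\rho)$ is $\varphi$-local, and likewise for $\rho'$. By \eqref{fill}, the finer digits of $(t,y)$ are uniformly distributed given either variable. Counting the cubes $[p]_{H\rho}$ and $[p]_{H\rho'}$ and dividing, we obtain
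\begin{equation}\label{transfer}
N([z^*]_\rho\mid\sV,[t,y]_\varphi,[z^*]_{\rho'})\lesssim(\rho/\rho')^2N([p]_{H\rho}\mid[p]_{H\rho'}).
\end{equation}

\smallskip\noindent\emph{Step 5: straight lines.}
Let $\theta\le1$ and $\sV=([t,y]_X,[b]_\theta)$, and take $b_*\in[b]_\theta$ in \eqref{straight}. Suppose that
\[
L^C\ge\rho\gtrsim1+\mu\theta^3X^2+\nu X^3\quad\text{and that $H\rho$ is porous.}
\]
We claim that there is an affine function $m(s,y)$, determined both by $(\sV,\ell)$ and by $(\sV,[p]_H)$, such that
\begin{equation}\label{flat}
z-G_1-m=O(\rho)\qquad\text{on }[t]_X .
\end{equation}

By \eqref{straight}, $z-G_1$ is affine along the curve up to $O(\rho)$. Choose $\varphi=L^{-C}$ so small that the slopes of $z$ and $G_1$ are at most $1/\varphi$. Apply Lemma \ref{convex} after an affine change of variables that turns $\varphi\times\varphi\times\rho$ boxes into cubes. Let $\rho'$ be the length of the longest vertical chord of the convex set. The set lies within $O(\rho')$ of the graph of an affine function $m$. Since the random point fills the set, $N([z]_\rho\mid[t,y]_\varphi,[z]_{\rho'})\gtrsim\rho'/\rho$. By \eqref{transfer} and porosity, $\rho'\approx\rho$. This proves \eqref{flat}.

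If $\mu\ll1$ and $\nu\ll1$, we can take $\theta=\rho=1$ and $X\gg1$. Then $G+G_1+m$ is a grain of length $rX$, which contradicts the choice of $r$. So $\mu\approx1$ or $\nu\approx1$. Put $j=3$ if $\nu\approx1$, and $j=2$ otherwise.

We record one consequence of \eqref{flat}. Suppose that $\rho\ge X$ and that $N([b]_\vartheta\mid\sV,[p]_H)\gg1$ for some $\vartheta\le\theta$. Differentiate \eqref{flat} along $\ell$ and along a copy over $(\sV,[p]_H)$, and compare with \eqref{tangent}. This gives $\beta=\partial_y(G_1+m)+O(\rho/(\vartheta X))$. Along the curve, the derivative of $\partial_y(G_1+m)$ is $\frac12\partial_bD_b^2G_1$. By \eqref{straight}, therefore,
\begin{equation}\label{whitney}
\beta=\beta_0+\frac12\int_{t_0}^tQ_b\,ds+O\Big(\frac\rho{\vartheta X}\Big),
\end{equation}
where $t_0$ is the left endpoint of $[t]_X$ and $\beta_0$ is determined by $(\ell,[t]_X)$. If $\theta=1$, we can take $\vartheta\approx1$.

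\smallskip\noindent\emph{Step 6: the choice of a scale.}
Choose $c\in(0,1/2]$ so that $L^{2c}\nu\le1$ if $j=2$. Let $\Lambda$ be a very small positive power of $L^c$, and put $\gamma=\Lambda^{-\sigma/4}$. If $j=3$, let $\theta=1$. If $j=2$, choose $\theta\in[\Lambda^{-C},\Lambda^{-1}]$ with $N([b]_{\theta^2}\mid[b]_\theta,[p]_H)\gg1$. By (a), one of the scales $\Lambda^{-2^i}$ with $2^i\le2/\eps$ will do.

Let $(\ell_1,t_1)$ be a copy of $(\ell,t)$ over $[p]_H$, with slope $b_1$. We can choose $X\in[L^{c/2},L^c]$ such that:
\begin{enumerate}
\item[(i)] $HX^j$, $H\theta^3(X/\Lambda)^j$ and $H(\gamma^{1/2}X)^j$ are porous;
\item[(ii)] $N([p]_{HX^j/\Lambda^2}\mid[p]_{HX^j/\Lambda})\lesssim\Lambda^{3-\sigma/2}$;
\item[(iii)] $N([b_1]_{\Lambda^{-2}}\mid\ell,[t]_{X/\Lambda})\lesssim\Lambda^{\sigma/8}N([b_1]_{\Lambda^{-2}}\mid\ell,[t]_{X/\Lambda^2})$.
\end{enumerate}
Indeed, each condition fails for only a small proportion of the exponents of $X$. For (i) and (ii) this follows from (b), since $\eta$ is small. For (iii), note that $N([b_1]_{\Lambda^{-2}}\mid\ell,[t]_X)$ is monotone in $X$ and lies between $1$ and $O(\Lambda^2)$.

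Apply \eqref{flat} with length $X$, angle $1$ and $\rho=X^j$. Condition on the $X$-local variable $([t,y]_X,m)$, and subtract $G_1+m$ from $z$. Now measure $s,y$ in units of $X$ and $z$ in units of $X^j$. We keep the letters $Q$ and $\beta$. All derivatives of $Q$ are now $\lesssim1$, and so are $z,z',\beta$. The error in \eqref{tangent} is $O(1/X)$. If $j=2$, then $|Q_{bbb}|\approx1$ at the random point. If $j=3$, then $|\cK|\approx1$ there, and $Q_{bbb}=O(1/X)$ everywhere.

By (i), formula \eqref{whitney} holds on $[t]_{1/\Lambda}$ with error $O(\Lambda^{-2})$; for $j=2$ we use $\vartheta=\theta^2$. If $j=3$, it also holds on $[t]_{\gamma^{1/2}}$ with error $O(\gamma)$.

\smallskip\noindent\emph{Step 7: the hairbrush.}
Let $s$ be a copy of $t_1$ over $\ell_1$, independent of everything else. Then $|s-t|\approx|b_1-b|\approx1$. Up to $O(\Lambda^{-2})$, by \eqref{tangent},
\begin{align*}
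y_1(s)&=y(t)+b_1(s-t),\\
z_1(s)&=z(t)+\big(z'(t)+(b_1-b)\beta\big)(s-t)+\int_t^s(s-s')\,Q(s',y_1(s'),b_1)\,ds' .
\end{align*}
Fix $\ell$ and $[t]_{1/\Lambda}$. By \eqref{whitney}, we may replace $\beta$ by a smooth function of $t$ with derivative $\frac12Q_b$. The derivative of $(y_1(s),z_1(s))$ in $t$, with $b_1$ and $s$ fixed, is then $(b-b_1)(1,\chi)$, where
\begin{equation}\label{chi}
\chi=\beta+(s-t)\Big[\frac{Q(b_1)-Q(b)}{b_1-b}-\frac12Q_b(b)\Big]+\int_t^s(s-s')\,Q_y(s',y_1(s'),b_1)\,ds' .
\end{equation}
In the bracket $Q$ is evaluated at $(t,y(t),\cdot)$. Put
\[
\sA=(\ell,[t]_{1/\Lambda},[b_1]_{\Lambda^{-2}}),\qquad\sP=[x_1(s)]_{\Lambda^{-2}},\qquad\sV=([s]_{\Lambda^{-2}},[x_1(s)]_{1/\Lambda}).
\]
Given $(\sA,\sV)$, the square $\sP$ lies within $O(\Lambda^{-2})$ of a line of slope $\chi+O(1/\Lambda)$, and it determines $[t]_{\Lambda^{-2}}$. By (iii) and the chain rule,
\[
N(\sP\mid\sA,\sV)\gtrsim N([t]_{\Lambda^{-2}}\mid\sA)\gtrsim\Lambda^{1-\sigma/8}.
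\]

Let $\chi'$ be the slope of a copy of $\sA$ over $(\sP,\sV)$. If $|\chi-\chi'|\gg1/\Lambda$, the two lines share $\lesssim|\chi-\chi'|^{-1}$ squares. Lemma \ref{two} then gives $N(\sP\mid\sV)\gtrsim\Lambda^{2-\sigma/4}|\chi-\chi'|$. On the other hand, (ii) and \eqref{transfer}, applied to $(\ell_1,s)$, give $N(\sP\mid\sV)\lesssim\Lambda^{2-\sigma/2}$. Hence $|\chi-\chi'|\lesssim\gamma$. We conclude that
\[
[\chi]_\gamma\text{ is determined by }(\ell_1,s).
\]

Suppose that $j=2$. Given $(\ell_1,t_1,s)$, the slope $b$ is spread, and it enters \eqref{chi} only through the bracket. So the bracket equals a constant $k$ up to $O(\gamma)$. Apply Lemma \ref{remez} to
\[
b\mapsto Q(b_1)-Q(b)-(b_1-b)\big(\tfrac12Q_b(b)+k\big).
\]
Its second derivative is $-\frac12(b_1-b)Q_{bbb}(b)$. Hence $|Q_{bbb}|\lesssim\gamma$ at the random point, a contradiction.

Suppose that $j=3$. The bracket is $\frac12Q_b(b_1)+O(1/X)$. Fix $(\ell_1,s,[t_1]_{\gamma^{1/2}})$ and use \eqref{whitney} along $\ell_1$. Up to $O(\gamma)$, $\chi$ is a smooth function of $t_1$ with derivative $-(s-t_1)\cK$, which has size $\approx1$. Hence $N([\chi]_\gamma\mid\ell_1,s)\gtrsim\gamma^{-1/2}$, again a contradiction.
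\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}]
It suffices to prove each estimate with a loss $\delta^{-C\eps}$, where $C$ may depend on the order of the derivatives involved. Note that if $R\approx H$, every flat square through $\ell$ is a patch of defect $1$.

Let $\rho=\delta^{h_0}$. If $\mathcal P'=3$ almost everywhere on $[0,h_0]$, take $H=R=1$. Otherwise choose $h\in(0,h_0]$ within $\eps$ of the essential supremum of $\{\mathcal P'<3\}\cap[0,h_0]$, such that $h$ is a density point of $\{\mathcal P'<3-\sigma\}$ for some $\sigma>0$. With $H=\delta^h$ we have $H^3N([p]_H)\lesssim\delta^{-3\eps}\rho^3N([p]_\rho)$.

Choose the scale $R\in[H,1]$ to minimize $R^\eps N([x'(t)]_R\mid[p]_H)$, and put $\sT=[\ell]_R$. Then $N(\sT\mid[p]_H)\lesssim R^{-\eps}$. If $R\approx H$, take $\sW=\sT$; the required bound holds because $N([p]_H\mid\sT)\gtrsim1/H$.

Otherwise condition on $\sT$, and replace $x$ by $(x-x_{\sT})/R$, where $x_{\sT}$ is the central solution. The new equation again has bounded derivatives. Let $\tilde p$ be the new point. For $H'\le R$, the digits of $t$ between $H'/R$ and $H'$ are uniformly distributed, so
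\[
N([\tilde p]_{H'/R}\mid\sT)\approx R\,N([p]_{H'}\mid\sT).
\]
Conditioning can only decrease the increments of $\mathcal P$. Thus (b) holds at the scale $H/R$, and (a) holds by the choice of $R$. Proposition \ref{grow} gives a grain $g$ of length $r\ge\delta^\eps$. Let $\sW=(\sT,[t,y]_r,g)$. By \eqref{fill},
\[
N(\sW)\,(rR/H)^2R^{-1}\lesssim N(\sT,[p]_H)\lesssim R^{-\eps}N([p]_H),
\]
which is the required bound on $N(\sW)$.

Let $\Sigma(Ry,Rb)$ be the solution with rescaled data $(y,g,b,g_s+bg_y)$ at the centre of $[t]_r$. It passes within $O(H/r)$ of $\ell$. By \eqref{Delta} and \eqref{Qg}, the function $\Delta$ of these solutions is $\lesssim\delta^{-C\eps}H/R$, with its derivatives in $(s,y,b)$. Since
\[
dy(s)\wedge dz(s)=dy(s)\wedge d\Delta(s),
\]
this gives the bound on $\omega_s$. Finally, let the initial time vary, and regard $F(\Sigma)/R$ as a function of $(s,y,b)$. It is $O(H/(Rr))$ at the random point, because $F(\ell)=0$. Lemma \ref{remez} bounds its derivatives. Cutting the domain of $\Sigma$ into squares completes the proof.
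\end{proof}

\section{$d(\phi)=3-c(\phi)$}

We return to the analytic phase $\phi$, and extend $f$ smoothly outside a neighbourhood of its curves. For a patch, put $J=\sup|\omega_\infty(\partial_1\Sigma,\partial_2\Sigma)|$.

\begin{lemma}\label{ineq}
Let $S$ be a piece of rank $2$. Every patch of size $R$ and defect $\kappa$, lying in a small neighbourhood of a compact subset of $S$, satisfies $J/\kappa\lesssim(\kappa R)^{-c(S)}$.
\end{lemma}

\begin{proof}
We may assume that $\kappa\ll1$ and $c(S)<1$. Projecting the patch to $S$ changes its tangent planes by $O(\kappa)$. Finitely many derivatives of $\omega_s$ span $U$, uniformly on compact sets. So the tangent planes have defect $O(\kappa)$, and each derivative of this bound costs a factor $1/R$. If $\omega_\infty\in U$, then $J\lesssim\kappa$. If $e<0$, there is no such patch. In the remaining cases $J\lesssim1$, and we note that
\begin{equation}\label{k}
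\kappa\gtrsim R^{k-1}\quad\Longrightarrow\quad1/\kappa\lesssim(\kappa R)^{-(1-1/k)}.
\end{equation}

If $\dim S=3$, the compressing planes are defined by a contact form. Its pullback is $O(\kappa)$, while the pullback of its differential is $\approx1$. Hence $\kappa\gtrsim R$, and \eqref{k} applies with $k=2$.

Let $\dim S=4$. By Lemma \ref{tri}, the patch lifts to the space of pairs $(\ell,\lambda)$ with $\eta^1,\eta^2=O(\kappa)$. By \eqref{streq},
\[
\eta^0=O(\kappa/R),\qquad\Psi=O(\kappa/R^2)
\]
on the patch. In the conic case we may assume that $\kappa\ll R^2$, by \eqref{k} with $k=3$. In both cases $\lambda$ then stays near one root $\lambda_0$, of multiplicity $m$ say. With $\tau=\sup|\lambda-\lambda_0|$ we have
\[
\kappa\gtrsim\tau^m\quad\text{(spherical)},\qquad\kappa\gtrsim\tau^mR^2\quad\text{(conic)}.
\]

Suppose that the root is transversal. It is not integrable, since $c(S)<1$. So $d(\lambda-\lambda_0)$ does not vanish on $\cD$ near the root. Unless $\kappa\gtrsim R$, it has size $\approx1$ on the patch, and $\tau\gtrsim R$. In either case $\kappa\gtrsim R^{k-1}$, where $k$ is the order of the root, and \eqref{k} applies.

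Otherwise we are in the conic case, and $\omega_\infty$ vanishes at the root to order $i\in\{1,2\}$. Write $\kappa=aR^2$ with $a\le1$. Then
\[
J/\kappa\lesssim1+\tau^i/\kappa\lesssim1+a^{-1+i/m}R^{-2}\lesssim(aR^3)^{-\max(2/3,\,1-i/m)} .
\]
The exponent is $2/3$ unless $m=4$ and $i=1$, when it is $3/4$.
\end{proof}

\begin{lemma}\label{construct}
Let $O$ be an open subset of a piece $S$ of rank $2$, and let $\xi(O)$ contain a closed square $Q$. There is a compact set $E\subset O$ with $\xi(E)\supset Q$ whose curves fill a set of Hausdorff dimension at most $3-c(S)$.
\end{lemma}

\begin{proof}
We may assume that $c(S)>0$, and work locally. We first construct maps $\Sigma_\ell:[-R,R]^2\to S$ with $\Sigma_\ell(0)=\ell$, which belong to an analytic family. They will have defect $O(\kappa)$ and $|\omega_\infty|\approx J$, with $R\to0$ and with $\log(J/\kappa)/\log(1/\kappa R)$ as close to $c(S)$ as we like.

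If $c(S)=1$, use integral surfaces, with $J=1$ and $\kappa=R^k$ for $k$ large. If $\dim S=3$, use discs tangent to the root, with $J=1$ and $\kappa=R$.

Otherwise let $X_1,X_2$ be a frame of $\cD$, and let $\Sigma_\ell(\zeta)$ be the projection of
\[
\exp(\zeta_1X_1)\exp(\zeta_2X_2)(\ell,\lambda).
\]
By \eqref{streq} and Gronwall's inequality, $\eta^0=O(R\sup|\Psi|)$ and $\eta^1,\eta^2=O(R^2\sup|\Psi|)$ on this surface. In the conic case, any transversal $\lambda$ gives $J=1$ and $\kappa=R^2$. Starting from a transversal root of order $k$, we have $|\lambda-\lambda_0|\lesssim R$ on the surface, so $J=1$ and $\kappa=R^{k-1}$. In the last case of Definition \ref{cdef}, start from $\lambda_0+\tau$. The graph of $\lambda_0$ is invariant by Lemma \ref{quartic}, so $|\lambda-\lambda_0|\approx\tau$ on the surface. Thus $J=\tau$ and $\kappa=\tau^4R^2$, and we let $R$ be a small power of $\tau$.

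Put $\delta=\kappa R$. Choose $\ell$ uniformly in a relatively compact open subset of $O$ whose image contains $Q$, and fix $\xi_0\in Q$. For fixed $\zeta$, the map $\ell\mapsto\Sigma_\ell(\zeta)$ is $C^1$-close to the identity. So the set $\{\zeta:|\xi(\Sigma_\ell(\zeta))-\xi_0|\le\delta\}$ has expected area $\gtrsim R^2\delta^2$. Its area is always $\lesssim\delta^2/J$, by the area formula and uniform finiteness in analytic families. Hence it is nonempty with probability $\gtrsim JR^2$.

It follows that $\lesssim(JR^2)^{-1}$ random patches come within $\delta$ of every point of a $\delta$-net of $Q$. The $O(\delta)$-neighbourhood $O_1$ of their union in $S$ satisfies $\xi(O_1)\supset Q$ and $\overline{O_1}\subset O$. By Lemma \ref{yomdin}, the curves of one patch are covered by $\lesssim R\delta^{-2}$ balls of radius $\delta$. So those of $O_1$ are covered by $\lesssim\delta^{-3}\kappa/J$ such balls. Repeat the construction inside $O_1$ with a much smaller $\delta$, and so on, and put $E=\bigcap\overline{O_n}$.
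\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1)]
We begin with the upper bound. Choose a subanalytic section $\xi\mapsto\ell(\xi)$ over $B\setminus B_0$, with values in pieces satisfying $c(S)\ge c(\phi)$. After enlarging $B_0$, it is continuous and stays locally in one piece. Cover $B\setminus B_0$ by a locally finite family of small closed squares $Q_i$. Apply Lemma \ref{construct} within distance $1/i$ of $\ell(Q_i)$ to obtain sets $E_i$. The closure of $\bigcup E_i$ contains every direction. The points added by the closure lie in the frontier of the graph of the section, which has dimension at most $1$. Their curves fill a set of dimension at most $2$. We obtain a $\phi$-Kakeya set of dimension at most $3-c(\phi)$.

For the lower bound, let $K$ be a $\phi$-Kakeya set and let $s>\dim_HK$. There is an open set of directions over which every piece has rank $2$ and $c(S)\le c(\phi)$. So there is a compact subset of one such piece $S$ which contains curves of $K$ for a set of directions of positive outer measure.

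The usual dyadic pigeonholing now gives a sequence $\delta\to0$, a family of $\lesssim\delta^{-s}$ cubes of side $\delta$, and $\approx\delta^{-2}$ of these curves with $\delta$-separated directions, each of which spends time $\gtrsim1$ in the cubes. Choose $\ell$ uniformly among these curves, and $t$ uniformly among its times in the cubes. Theorem \ref{structure} with $\rho=\delta$ gives
\[
N(\sW)RH\lesssim\delta^{3-s}.
\]
By Lemmas \ref{yomdin} and \ref{ineq}, with $\kappa=H/R$,
\[
N([\xi]_H\mid\sW)\lesssim\frac RH\Big(1+\frac J\kappa\Big)\lesssim\frac RH\,H^{-c(\phi)}.
\]
Therefore
\[
\delta^{-2}\approx N([\xi]_\delta)\lesssim N(\sW)\,\frac RH\,H^{-c(\phi)}\Big(\frac H\delta\Big)^2\lesssim\delta^{1-s-c(\phi)} .
\]
Hence $s\ge3-c(\phi)$, and Theorem \ref{main} is proved.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BM} E. Bierstone and P. Milman, \emph{Semianalytic and subanalytic sets}, Publ. Math. IH\'ES 67 (1988), 5--42.
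\bibitem{Bou} J. Bourgain, \emph{$L^p$-estimates for oscillatory integrals in several variables}, Geom. Funct. Anal. 1 (1991), 321--374.
\bibitem{CDT} S. Casey, M. Dunajski and P. Tod, \emph{Twistor geometry of a pair of second order ODEs}, Comm. Math. Phys. 321 (2013), 681--701.
\bibitem{Cor} A. C\'ordoba, \emph{The Kakeya maximal function and the spherical summation multipliers}, Amer. J. Math. 99 (1977), 1--22.
\bibitem{Du} J. Du, \emph{A fraction dimensional Kakeya compression}, arXiv:2610.05404.
\bibitem{Gro} D. Grossman, \emph{Torsion-free path geometries and integrable second order ODE systems}, Selecta Math. 6 (2000), 399--442.
\bibitem{GGNSZ} S. Guo, L. Guth, A. Nadjimzadah, M. Shen and R. Zhang, \emph{Curved Kakeya problems and the projective geometry of paths}, arXiv:2607.27629.
\bibitem{Guth} L. Guth, \emph{Degree reduction and graininess for Kakeya-type sets in $\R^3$}, Rev. Mat. Iberoam. 32 (2016), 447--494.
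\bibitem{Hru} E. Hrushovski, \emph{On pseudo-finite dimensions}, Notre Dame J. Form. Log. 54 (2013), 463--495.
\bibitem{KLT} N. Katz, I. {\L}aba and T. Tao, \emph{An improved bound on the Minkowski dimension of Besicovitch sets in $\R^3$}, Ann. of Math. 152 (2000), 383--446.
\bibitem{N1} A. Nadjimzadah, \emph{New curved Kakeya estimates}, arXiv:2503.15760.
\bibitem{N2} A. Nadjimzadah, \emph{Bourgain's condition, sticky Kakeya, and new examples}, arXiv:2511.10918.
\bibitem{N3} A. Nadjimzadah, \emph{Lifting curved Kakeya sets to linear Kakeya sets}, arXiv:2609.06299.
\bibitem{WZ} H. Wang and J. Zahl, \emph{Volume estimates for unions of convex sets, and the Kakeya set conjecture in three dimensions}, arXiv:2502.17655.
\bibitem{Wolff} T. Wolff, \emph{An improved bound for Kakeya type maximal functions}, Rev. Mat. Iberoam. 11 (1995), 651--674.
\bibitem{YC} Y. Yomdin and G. Comte, \emph{Tame Geometry with Application in Smooth Analysis}, Lecture Notes in Math. 1834, Springer, 2004.
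\end{thebibliography}

\end{document}
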